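\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\M}{\mathbb M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathbb L}
\newcommand{\T}{\mathbb T}
\newcommand{\A}{\mathbb A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\CLE}{\mathrm{CLE}}

\title{Level line of the integer-valued Gaussian free field\\ at the roughening temperature}
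\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the integer-valued Gaussian free field in a planar Jordan domain, with boundary values $0$ and $1$ on two complementary arcs. We prove that at the roughening temperature the step between the two arcs converges to $\SLE_4$ in the Hausdorff distance. The proof starts from the recently established Gaussian limit on the torus, and follows Wirth's method of bounding moment generating functions uniformly in the boundary condition.
\end{abstract}

\section{Introduction and main results}
Fr\"ohlich and Spencer \cite{FS81} proved in 1981 that the two-dimensional integer-valued Gaussian free field is rough at high temperature. Contour lines of rough surfaces are predicted to have conformally invariant scaling limits; see \cite{KH95} and the questions in \cite[Chapter 10]{She05}. For the real-valued free field, Schramm and Sheffield \cite{SS09} proved that the limit is $\SLE_4$. For the integer-valued field, the scaling limit of the heights is now known throughout the rough phase \cite{BPR24,OAI26}, but to our knowledge that of a level line has not been identified at any temperature in this phase. Here we identify it at the roughening temperature. Our method comes from Wirth's paper \cite{Wir19} on the maximum of the field.

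\subsection{Integer-valued Gaussian free field}
Let $D\subset\R^2$ be a Jordan domain, and let $a,b\in\partial D$ divide its boundary into two open arcs $\partial^0$ and $\partial^1$. Write $\LL_n=n^{-1}\Z^2$. Let $D_n$ be the domain enclosed by a simple circuit in $\LL_n$, and assume that $\partial D_n\to\partial D$ uniformly as parametrized curves. Two edges of the circuit, with midpoints $a_n\to a$ and $b_n\to b$, divide its vertices into the corresponding arcs $\partial^0_n$ and $\partial^1_n$.

The \emph{integer-valued Gaussian free field} (IV-GFF) at inverse temperature $\beta>0$ gives an integer-valued function $m$ with prescribed boundary values a probability proportional to
\begin{equation}\label{eq-weight}
\exp\Big[-\frac\beta2\sum_{j\sim l}(m_j-m_l)^2\Big],
\end{equation}
each edge being counted once. We write $\P^{01}_n$ for its law in $D_n$ with $m=0$ on $\partial_n^0$ and $m=1$ on $\partial^1_n$. We view $m$ as a distribution through $m(f)=n^{-2}\sum_j m_jf(j)$.

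There is a threshold $\beta_c\in(0,\infty)$ such that the variance at the center of a box with zero boundary values diverges with the box exactly when $\beta\le\beta_c$ \cite{FS81,AHPS21,Lam22}. By \cite{OAI26}, for such $\beta$ the field on a torus converges to $\sigma=\sigma(\beta)>0$ times the continuum Gaussian free field (GFF), and $\sigma(\beta_c)^2=2/\pi$. The precise statement is Theorem~\ref{thm-torus} below. Set
\[
\Gamma=u+\sigma\Phi,
\]
where $\Phi$ is the zero-boundary GFF in $D$, with covariance $(-\Delta)^{-1}$, and $u$ is the harmonic measure of $\partial^1$.

Given $m$, declare each edge $\{j,l\}$ \emph{open} independently with probability
\begin{equation}\label{eq-open}
1-\exp\big(-2\beta\max(m_jm_l,0)\big).
\end{equation}
Let $\cC_n$ be the set of vertices joined to $\partial^1_n$ by open edges. Note that $m\ge1$ on $\cC_n$. Our first result holds in the whole rough phase. It identifies the limit of $\cC_n$ as the \emph{first passage set} $\A$ of $\Gamma$. Informally, this is the set of points joined to the boundary by a path on which $\Gamma\ge0$ (see Section~\ref{sec-continuum}).

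\begin{theorem}\label{thm-fps}
Let $0<\beta\le\beta_c$. Under $\P^{01}_n$, the pair $(m,\cC_n\cup\partial D_n)$ converges in law to $(\Gamma,\A)$, the first coordinate in $H^{-2}_{\rm loc}(D)$ and the second in the Hausdorff distance.
\end{theorem}

Our main result concerns the lattice level line itself. In each face of $D_n$, join the center to the midpoint of every side that has one endpoint in $\{m\le0\}$ and the other in $\{m\ge1\}$. Let $\gamma_n$ be the connected component of $a_n$ in the union of these segments. By parity it contains $b_n$.

\begin{theorem}\label{thm-sle}
Let $\beta=\beta_c$. Under $\P^{01}_n$, the set $\gamma_n$ converges in law, in the Hausdorff distance, to the trace of chordal $\SLE_4$ in $D$ from $a$ to $b$. The convergence holds jointly with that of $m$, and the limit is the level line of $\Gamma$ at height $1/2$.
\end{theorem}

Since $\SLE_4$ is a simple curve, every path from $a_n$ to $b_n$ within $\gamma_n$ has the same limit. So it does not matter how one resolves faces in which four segments meet.

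\subsection{Real-valued Gaussian free field}
The theorem of Schramm and Sheffield rests on a height gap lemma, which says that the effective boundary values on the two sides of a lattice level line differ by a deterministic constant. A second approach uses Lupu's extension of the field to the edges \cite{Lup16}, which is the origin of \eqref{eq-open}. With it, Aru, Lupu and Sep\'ulveda \cite{ALS20b} proved the real-valued analog of Theorem~\ref{thm-fps}, and Hausdorff convergence of the boundary of the cluster. Both approaches use that conditional means are exactly harmonic, and the second also uses the isomorphism with loop soups. Neither fact is available for integer heights.

We do not need a height gap lemma, for the following reason. The height gap of $\sigma\Phi$ is $\sigma\sqrt{\pi/2}$, which equals $1$ at $\beta_c$. The cluster of $\{m\ge1\}$ grown from $\partial_n^1$ and the cluster of $\{m\le0\}$ grown from $\partial^0_n$ therefore have the same frontier in the limit, and $\gamma_n$ is trapped between them. This does not finish the proof, because Hausdorff limits do not see thin channels through a cluster. Excluding such channels takes up most of Section~\ref{sec-sle}.

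\subsection{Discussion}
Wirth's idea is that the moment generating function of the symmetrized field has a Gaussian lower bound for \emph{every} boundary condition, so that a Gaussian upper bound is needed only for flat boundary conditions. The Markov property then gives control of a subdomain under typical boundary values, and the Cauchy--Schwarz inequality gives lower bounds on probabilities. Garban and Sep\'ulveda \cite{GS24} extended the lower bound to shifted heights. We prove it with the sharp constant for all $\beta\le\beta_c$ (Proposition~\ref{prop-lower}), using the inequality of Regev and Stephens-Davidowitz \cite{RSD17} in place of the Fr\"ohlich--Spencer expansion. That inequality was brought to this model in \cite{AHPS21} and is also central to \cite{OAI26}. Once the two bounds match, they measure the capacity of an explored cluster. They thereby replace the exact formulas of Lupu and Werner \cite{LW18} for the real-valued field.

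Our theorems rely on the preprint \cite{OAI26}, through Theorem~\ref{thm-torus} only. That paper also treats Dirichlet domains, and we claim no novelty for the zero-boundary limit in a square. We derive it from the torus limit because the derivation gives cluster estimates that we need anyway. We do not prove convergence of $\gamma_n$ as a parametrized curve, and we do not identify its limit for $\beta<\beta_c$.

Section~\ref{sec-prelim} collects notation and known results. Section~\ref{sec-overview} reduces Theorem~\ref{thm-fps} to estimates that are proved in Section~\ref{sec-estimates} and the appendix. Section~\ref{sec-sle} proves Theorem~\ref{thm-sle}.

\section{Notation and preliminaries}\label{sec-prelim}
We fix $\beta\le\beta_c$ and a large open square $Q\supset\overline D$ with integer corners. Constants $c,C>0$ never depend on $n$, and estimates are meant for large $n$. For $K\subset\LL_n$ containing $\LL_n\setminus Q$ and $h:K\to\Z$ vanishing outside $Q$, let $\P_{K,h}$ be the IV-GFF with $m=h$ on $K$. Let $Z_K(h)$ be its partition function, and put $\P_K=\P_{K,0}$. We use the same notation on the torus $\T_n=\LL_n/\Z^2$, where for $K=\emptyset$ heights are taken modulo constants. The laws in $D_n$ with constant boundary values $0$ and $1$ are $\P^0_n$ and $\P^1_n$. Finally,
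\[
X_g=\sum_{j\sim l}(m_j-m_l)(g(j)-g(l)),\qquad \cD(g)=\int|\nabla g|^2 .
\]
For smooth compactly supported $g$ we have $X_g=m(f_n)$, where $f_n\to-\Delta g$ uniformly.

\subsection{The Green's function}
For a closed set $K\supset\R^2\setminus Q$ and bounded $f$, let
\[
G_K(f)=\sup_{g\in C_c^\infty(K^c)}\Big(2\int fg-\cD(g)\Big).
\]
This is the quadratic form of the Dirichlet Green's function of $K^c$. Its lattice analog $G^n_{K_n}(f)$ is $\beta$ times the variance of $m(f)$ for the real-valued field pinned on $K_n$.

A subset of $\LL_n$ is \emph{$\delta$-regular} if all its components have diameter at least $\delta$. A sequence of sets is \emph{regular} if its terms are $\delta$-regular for a fixed $\delta>0$ and it converges in the Hausdorff distance. For a regular sequence $K_n\to K$ and continuous $f$,
\begin{equation}\label{eq-green}
G^n_{K_n}(f)\to G_K(f).
\end{equation}
This standard fact follows from the invariance principle and the Beurling estimate \cite{LL10}: a walk or Brownian motion that comes close to a $\delta$-regular set hits it soon afterwards.

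The next lemma sweeps a test function towards the boundary. We write $H_O\chi$ for the harmonic extension to $O$ of $\chi|_{\partial O}$.

\begin{lemma}\label{lm-sweep}
Let $O\subset Q$ be a simply connected domain and $0\le\varphi\in C_c^\infty(O)$. Let $w\in H^1_0(O)$ solve $-\Delta w=\varphi$. There are $g_\epsilon\in C^\infty_c(O)$ such that $f_\epsilon:=\varphi+\Delta g_\epsilon\ge0$ and $\cD(w-g_\epsilon)\to0$ as $\epsilon\to0$. For every smooth $\chi$ and every closed $T\supset(\R^2\setminus Q)\cup(\partial O\cap\supp\chi)$,
\[
\int\chi f_\epsilon\to\int\varphi H_O\chi,\qquad G_T(\chi f_\epsilon)\to0 .
\]
\end{lemma}
\begin{proof}
Take $g_\epsilon=\theta_\epsilon(w)$, where $\theta_\epsilon$ is smooth and convex, vanishes near $0$, and has slope $1$ on $[\epsilon,\infty)$. Then $\cD(w-g_\epsilon)\to0$. For small $\epsilon$ we have $f_\epsilon=\theta_\epsilon''(w)|\nabla w|^2$, which is nonnegative and supported in $\{w\le\epsilon\}$. It has the same integral as $\varphi$ against every harmonic function, and this gives the first limit. If $\psi\in C_c^\infty(T^c)$, then $\chi\psi$ vanishes near $\partial O$. Hence
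\[
\int\chi f_\epsilon\psi=\int_O\nabla(w-g_\epsilon)\cdot\nabla(\chi\psi)\le C\,\cD(w-g_\epsilon)^{1/2}\cD(\psi)^{1/2},
\]
which gives the second.
\end{proof}

\subsection{Lattice Gaussian inequalities}
The law $\P_K$ is a centered Gaussian measure on a lattice, and $\P_{K,h}$ is the Gaussian measure on a coset of that lattice.

\begin{lemma}[\cite{RSD17}; see also \cite{AHPS21}]\label{lm-rsd}
Let $X$ be a linear functional of the heights.
\begin{enumerate}[(a)]
\item $Z_K(h+h')Z_K(h-h')Z_K(0)^2\ge Z_K(h)^2Z_K(h')^2$, and $Z_K(h)\le Z_K(0)$.
\item $\E_{K,h}[e^X]\ge\exp\big(\E_{K,h}[X]+\frac12\Var_K(X)\big)$.
\item For a centered Gaussian measure on a lattice, $\E[e^X]$ and $\E[X^2]$ decrease on passing to a sublattice or increasing the quadratic form. They are at most their values for the real Gaussian measure on the span of the lattice.
\end{enumerate}
\end{lemma}
Part (b) is obtained by integrating \cite[Corollary 3.2]{RSD17} twice along a linear tilt; that corollary says that the covariance on any coset dominates the centered one. We refer to the last sentence of (c) as \emph{Gaussian domination}. It shows that changing $g$ by a function of vanishing Dirichlet energy does not affect the limits below.

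\begin{theorem}[\cite{OAI26}]\label{thm-torus}
For every $\beta\le\beta_c$ there is $\sigma>0$ such that, for the IV-GFF on $\T_n$ and every smooth $g$ on $\R^2/\Z^2$,
\[
\lim_{n\to\infty}\log\E_\emptyset[e^{X_g}]=\tfrac12\sigma^2\cD(g).
\]
If $\beta=\beta_c$, then $\sigma^2=2/\pi$.
\end{theorem}
This is the nearest-neighbor case of the first theorem of \cite{OAI26}, with the extension to arbitrary side lengths stated after it, applied to $f=-\Delta g$. The heights there are $2\pi m$ and the temperature is $\pi^2/\beta$. The covariance coefficient there is $4\pi^2\sigma^2$, with critical value $8\pi$.

By Lemma~\ref{lm-rsd}(c), for every sequence $K_n\subset\T_n$,
\begin{equation}\label{eq-upper}
\limsup_n\log\E_{K_n}[e^{X_g}]\le\tfrac12\sigma^2\cD(g),\qquad
\limsup_n\Var_{K_n}(X_g)\le\sigma^2\cD(g).
\end{equation}
The same holds in $Q$ for $g\in C_c^\infty(Q)$, since $Q$ embeds in a larger torus and $\cD$ is scale invariant.

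We say that $g$ is \emph{saturated} for $(K_n)$ if $\Var_{K_n}(X_g)\to\sigma^2\cD(g)$. Saturation persists when the sets $K_n$ are made smaller. By \eqref{eq-upper} and the parallelogram identity, saturated functions form a vector space. By Lemma~\ref{lm-rsd}(b), the corresponding variables $X_g$ converge jointly to Gaussians, together with their moment generating functions.

\subsection{Clusters and the Markov property}\label{sec-clusters}
The IV-GFF is a Markov field. It satisfies the FKG inequality and is stochastically increasing in its boundary values. The open edges with positive endpoints can be realized as an increasing function of $m$ and of independent uniform variables, so the last two properties extend to them.

Let $\omega$ be the set of all open edges. Its components, isolated vertices included, are called \emph{clusters}. The \emph{mass} of a cluster $C$ is $\nu_C(1)$, where $\nu_C(f)=n^{-2}\sum_{j\in C}|m_j|f(j)$. In the joint law of $(m,\omega)$, a closed edge has weight $\exp[-\frac\beta2(|m_j|+|m_l|)^2]$. So, given $(|m|,\omega)$, the clusters that avoid the boundary carry independent uniform signs.

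A \emph{centered field off $K$} is a law whose density with respect to $\P_K$ is proportional to $\prod_je^{-\alpha_j|m_j|}$, where $\alpha\ge0$ is supported on the neighbors of $K$. Suppose that we condition on certain clusters and their heights, including all clusters of vertices with nonzero boundary value. By the formula for closed edges, the remaining heights then form a centered field off the union of these clusters and the boundary.

The function $e^{-\alpha|x|}$ is a mixture of centered Gaussian functions of $x$. Hence Lemma~\ref{lm-rsd}(c) gives
\begin{equation}\label{eq-dom}
\E[e^{m(f)}]\le\E_K[e^{m(f)}]\le\exp\big(G_K^n(f)/2\beta\big)
\end{equation}
for a centered field off $K$, and the corresponding bounds on variances. These bounds do not need the restriction on the support of $\alpha$.

\begin{lemma}[Absolute-value FKG, cf.\ \cite{LO24}]\label{lm-abs}
For a centered field, or an IV-GFF with nonnegative boundary values, $(|m|,\omega)$ is positively associated. This remains true given the states of some edges and the values of $|m|$ at their endpoints.
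\end{lemma}
\begin{proof}
The law of $|m|$ is a product of single-site weights times an Ising partition function with couplings $\beta|m_j||m_l|$. Here the boundary is wired, and the conditioned edges are contracted or deleted. By the Griffiths inequalities, this law satisfies the FKG lattice condition. Given $|m|$, the law of $\omega$ is an FK--Ising measure, which is positively associated and increasing in $|m|$.
\end{proof}
In particular, $(|m|,\omega)$ decreases stochastically when more vertices are pinned to zero or when factors $e^{-\alpha_j|m_j|}$ are inserted.

\subsection{First passage sets and level lines}\label{sec-continuum}
We use the following existence and uniqueness theorem of Aru, Lupu and Sep\'ulveda \cite[Section 4]{ALS20a}. Let $\Gamma$ be $\sigma\Phi$ plus a harmonic function with nonnegative, piecewise constant boundary values. There is a connected, compact, Lebesgue-null set $A$ with $\partial D\subset A\subset\overline D$, coupled with $\Gamma$, such that
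\begin{equation}\label{eq-fps}
\Gamma=\nu+\sigma\Phi^A .
\end{equation}
Here $\nu$ is a nonnegative measure on $A$, and given $(A,\nu)$ the field $\Phi^A$ is a zero-boundary GFF in $D\setminus A$. (Lebesgue-null refers to $A\cap D$.) Every such set is almost surely equal to the same measurable function $\A$ of $\Gamma$.

Now let $\sigma^2=2/\pi$. The boundary values of $(\Gamma-\frac12)/\sigma$ are then $\pm\sqrt{\pi/8}$. By \cite{SS13}, $\Gamma$ determines a level line $\eta$, which is an $\SLE_4$ from $a$ to $b$. It is a simple curve that meets $\partial D$ only at its endpoints. It splits $D$ into Jordan domains $D^0$ and $D^1$, in which $\Gamma$ is conditionally a free field with boundary values $0$ and $1$ respectively. By uniqueness, $\A$ is the union of $\partial D$ and the first passage set of the field in $D^1$. Thus
\begin{equation}\label{eq-between}
\eta\subset\A\subset\partial D\cup\overline{D^1}.
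\end{equation}
The first passage set in $D^1$ contains the carpet of a $\CLE_4$ in $D^1$ \cite{ASW19,ALS20a}. The loops of $\CLE_4$ are disjoint Jordan curves which avoid the boundary, and only finitely many exceed any given diameter \cite{SW12}. By Whyburn's theorem \cite{Why58}, a homeomorphism of the plane maps the carpet onto the standard Sierpi\'nski carpet. It follows that, almost surely,
\begin{equation}\label{eq-carpet}
\text{every compact subset of $D^1$ is surrounded by a Jordan curve in $\A\cap D^1$.}
\end{equation}
The same statements hold for $1-\Gamma$ and $D^0$.

\section{Proof of Theorem~\ref{thm-fps} - overview}\label{sec-overview}
\subsection{Moment generating functions}
The main estimate is the following lower bound. Averaging it over $h$ and $-h$ removes the linear term, and gives the sharp form of Wirth's bound for the symmetrized field.

\begin{proposition}\label{prop-lower}
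Let $U\subset Q$ be open and $g\in C_c^\infty(U)$. There is a sequence $\epsilon_n\to0$ such that, for every $K$ disjoint from $U$, every boundary condition $h$ and every $t\in\R$,
\[
\E_{K,h}[e^{tX_g}]\ge\exp\Big(t\,\E_{K,h}[X_g]+\frac{t^2}2\big(\sigma^2\cD(g)-\epsilon_n\big)\Big).
\]
\end{proposition}

For flat boundary values the bound is attained, however irregular the boundary is.

\begin{proposition}\label{prop-centered}
Let $K_n\to K$ be regular and let $f$ be continuous. For any sequence of centered fields off $K_n$,
\[
\log\E[e^{m(f)}]\to\tfrac12\sigma^2G_K(f).
\]
\end{proposition}

Together, the two propositions determine the field in a subdomain under typical boundary values.

\begin{corollary}\label{cor-conditional}
Let $U$ be open with $\overline U\subset D$, and let $g\in C_c^\infty(U)$. The conditional moment generating function of $X_g$, given the heights outside $U$, converges pointwise in $\P_n^0$-probability to that of $N(0,\sigma^2\cD(g))$.
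\end{corollary}
\begin{proof}
Put $v=\sigma^2\cD(g)$. Let $\Psi_t$ and $\mu$ be the conditional expectations of $e^{tX_g}$ and $X_g$. Then
\[
\Psi_t\ge e^{t\mu+t^2(v-\epsilon_n)/2},\qquad \E^0_n[\Psi_t]\to e^{t^2v/2}.
\]
Taking $t=\pm1$ gives $\E^0_n[\cosh\mu]\to1$, so $\mu\to0$ in probability. Since $\E_n^0[e^{t\mu}]\ge1$, the difference between the two sides of the inequality tends to zero in $L^1$.
\end{proof}

Two further lemmas let us pass to non-constant boundary values.

\begin{lemma}\label{lm-contiguity}
For every compact $W\subset D$ there is $C$ such that $\P^{01}_n(\cE)\le C\,\P_n^0(\cE)^{1/2}$ for every event $\cE$ determined by the heights and open edges in $W$.
\end{lemma}

\begin{lemma}\label{lm-boundary}
Let $S_n\to S$ and $T_n\to T$ be regular, with $S,T$ disjoint and nonempty and $T_n\supset\LL_n\setminus Q$. Let $K_n\supset S_n\cup T_n$ and $0\le h_n\le\one_{S_n}$. There is $C$ such that, for every continuous $f\ge0$,
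\[
\limsup_n\E_{K_n,h_n}|m(f)|\le C\,G_T(f)^{1/2}.
\]
\end{lemma}

The propositions and lemmas are proved in Section~\ref{sec-estimates}. We first deduce Theorem~\ref{thm-fps} from them.

\subsection{Convergence of the field}
The law $\P_n^{01}$ lies stochastically between $\P_n^0$ and $\P^1_n$. Hence $\E^{01}_n[m(f)^2]\le C\|f\|_\infty^2$. Applied to Fourier modes, this gives tightness in $H^{-2}_{\rm loc}(D)$.

The conditional expectations in Corollary~\ref{cor-conditional} depend only on the heights adjacent to $U$, and are the same functions under $\P^0_n$ and $\P^{01}_n$. By Lemma~\ref{lm-contiguity}, they also converge in $\P_n^{01}$-probability. Therefore, under $\P_n^{01}$,
\begin{equation}\label{eq-bulk}
X_g\ \Rightarrow\ N(0,\sigma^2\cD(g))\qquad\text{for every }g\in C^\infty_c(D).
\end{equation}

Let $0\le\varphi\in C_c^\infty(D)$, and apply Lemma~\ref{lm-sweep} with $O=D$. Then $m(\varphi)-X_{g_\epsilon}-m(f_\epsilon)\to0$ in $L^2$ as $n\to\infty$. Write $1=\chi_0+\chi_1+\chi_2$ with smooth $\chi_i\ge0$, where $\chi_0$ vanishes near $\overline{\partial^1}$ and $\chi_1$ vanishes near $\overline{\partial^0}$. In what follows, $n\to\infty$ first and then $\epsilon\to0$.

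Apply Lemma~\ref{lm-boundary} with $S_n=\partial^1_n$. For $T$ take the union of $\R^2\setminus Q$ and a closed subarc of $\partial^0$ containing $\partial D\cap\supp\chi_0$. With Lemma~\ref{lm-sweep}, this gives $\E_n^{01}|m(\chi_0f_\epsilon)|\to0$. By symmetry, $\E_n^{01}|(1-m)(\chi_1f_\epsilon)|\to0$. A monotone coupling with $\P_n^0$, and the bound $\E^{01}_n[m_j]\le1$, give
\[
\E^{01}_n|m(\chi_2f_\epsilon)|\le\E_n^0|m(\chi_2f_\epsilon)|+\int\chi_2f_\epsilon+o(1)\ \longrightarrow\ \int\varphi H_D\chi_2 .
\]
Now let the restrictions of $\chi_0,\chi_1$ to $\partial D$ increase to the indicators of $\partial^0,\partial^1$. We obtain
\[
\lim_{\epsilon\to0}\limsup_n\E_n^{01}\Big|m(\varphi)-X_{g_\epsilon}-\int\varphi u\Big|=0 .
\]
This extends by linearity to all $\varphi\in C_c^\infty(D)$, with $g_\epsilon\to(-\Delta)^{-1}\varphi$ in $H^1_0(D)$. Together with \eqref{eq-bulk}, it shows that $m\Rightarrow\Gamma$.

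\subsection{Convergence of the cluster}
Write $m=\nu_n+Y_n$, where $\nu_n=m\one_{\cC_n}\ge0$. Given $\nu_n$, the field $Y_n$ is centered off the connected set $\cC_n\cup(\LL_n\setminus D_n)$. In particular $\E^{01}_n[\nu_n(1)]=\E^{01}_n[m(1)]$ is bounded. Let $(\Gamma,A,\nu)$ be a subsequential limit of $(m,\cC_n\cup\partial D_n,\nu_n)$. By Proposition~\ref{prop-centered}, it satisfies \eqref{eq-fps}. The set $A$ is connected, contains $\partial D$ and supports $\nu$.

It remains to see that $A\cap D$ is Lebesgue-null. Fix $z\in D$, and let $\varphi_k$ be a radial bump of unit mass about $z$ at scale $2^{-k}$. On $\{z\in A\}$ the conditional variances of $\Phi^A(\varphi_k)$ are bounded. On this event, therefore, $\Gamma(\varphi_k)\ge-C\sqrt{\log k}$ for all large $k$. But circle averages of the GFF form a Brownian motion, so $\liminf_k\Gamma(\varphi_k)/\sqrt k=-\infty$ almost surely. Hence $\P(z\in A)=0$. We conclude that $A=\A$, which proves Theorem~\ref{thm-fps}. \qed

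\section{Proofs of the estimates in Section~\ref{sec-overview}}\label{sec-estimates}
\subsection{Proofs of Propositions~\ref{prop-lower} and \ref{prop-centered}}
We need the following case of the zero-boundary limit, which is proved in the appendix.

\begin{proposition}\label{prop-square}
Let $\Pi\subset Q$ be an open square with sides parallel to the axes. Every smooth $g$ supported in the concentric open square of one quarter the side length is saturated for $(\LL_n\setminus\Pi)$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{prop-lower}]
By a partition of unity, $g$ is a finite sum of functions as in Proposition~\ref{prop-square}, with squares $\Pi\subset U$. Each is saturated for $(\LL_n\setminus U)$, and hence so is $g$. Since $\Var_K(X_g)\ge\Var_{\LL_n\setminus U}(X_g)$, the claim follows from Lemma~\ref{lm-rsd}(b).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-centered}]
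Let $g\in C_c^\infty(K^c)$. Condition on the heights outside a small neighborhood of $\supp g$, and apply Proposition~\ref{prop-lower} and Jensen's inequality. With the upper bounds \eqref{eq-upper} and \eqref{eq-dom}, this gives $\log\E[e^{tX_g}]\to t^2\sigma^2\cD(g)/2$.

Choose $g$ so that $G_K(f+\Delta g)$ is small. Then $\cD(g)$ is close to $G_K(f)$. By \eqref{eq-green} and \eqref{eq-dom},
\[
\limsup_n\log\E[e^{t(m(f)-X_g)}]\le t^2G_K(f+\Delta g)/2\beta .
\]
H\"older's inequality now gives both the upper and the lower bound.
\end{proof}

\subsection{The cost of raising a set}
Lemmas~\ref{lm-contiguity} and \ref{lm-boundary} both follow from the next estimate.

\begin{lemma}\label{lm-island}
Let $S_n,T_n$ be as in Lemma~\ref{lm-boundary}, and put $Z_k=Z_{S_n\cup T_n}(k\one_{S_n})$. Then $Z_1/Z_0\ge c$.
\end{lemma}
\begin{proof}
Sample $m$ from $\P_{S_n\cup T_n}$, and open edges according to \eqref{eq-open} for the field $1-m$. Let $\cE$ be the event that no open path joins $S_n$ to $T_n$. Changing the sign of $1-m$ on the clusters meeting $S_n$ shows that $\P(\cE)=Z_2/Z_0$.

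Put $G=G_{S\cup T}(1)$ and $G'=\limsup_n\max_\xi G^n_{S_n\cup T_n\cup\xi}(1)$, where $\xi$ ranges over paths from $S_n$ to $T_n$. By \eqref{eq-green}, $G'=G_{S\cup T\cup\xi}(1)$ for some continuum $\xi$ joining $S$ to $T$. A continuum is not polar, so $G'<G$.

Reveal the clusters meeting $S_n\cup T_n$. On them $m\le0$, and off them $1-m$ is a centered field. Proposition~\ref{prop-centered} and \eqref{eq-dom} therefore give, for $t>0$,
\[
\limsup_n\E[e^{tm(1)};\cE^c]\le e^{t|Q|+t^2\sigma^2G'/2},\qquad \E[e^{tm(1)}]\to e^{t^2\sigma^2G/2}.
\]
For a large fixed $t$, it follows that $\E[e^{tm(1)};\cE]\ge1$. By the Cauchy--Schwarz inequality, $\P(\cE)\ge\E[e^{2tm(1)}]^{-1}\ge c$.

Finally, $Z_1^2\ge Z_0Z_2$. To see this, take configurations with boundary values $(1,-1)$ and $(0,0)$ on $(S_n,T_n)$. Their maximum and minimum have boundary values $(1,0)$ and $(0,-1)$. The weight \eqref{eq-weight} is log-supermodular, so the four functions theorem \cite{AD78} applies.
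\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm-contiguity}]
We may assume that $W$ is a finite union of squares. Let $p$ be the law of $m|_W$ under $\P_n^0$. Apply Lemma~\ref{lm-island} with $S_n=W\cap\LL_n$ and $T_n=\LL_n\setminus D_n$. With Lemma~\ref{lm-rsd}(a), it gives
\[
p(x+1)\,p(x-1)\ge c\,p(x)^2\qquad\text{for every }x:S_n\to\Z .
\]
Let $L$ and $L_1$ be the densities with respect to $p$ of the laws of $m|_W$ under $\P^{01}_n$ and $\P_n^1$. Since $L_1(x)=p(x-1)/p(x)$,
\[
\E_n^1[L_1]=\sum_x\frac{p(x)^2}{p(x+1)}\le\frac1c .
\]
Both $L$ and $L_1$ are increasing. Indeed, each is the conditional expectation, given $m|_W$, of an increasing function of the heights next to the boundary. Consequently
\[
\E_n^0[L^2]=\E_n^{01}[L]\le\E^1_n[L]=\E_n^{01}[L_1]\le\E_n^1[L_1]\le 1/c .
\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm-boundary}]
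By a monotone coupling,
\[
\E_{K_n,h_n}|m(f)|\le\E_{K_n}|m(f)|+\E_{K_n,\one_{S_n}}[m(f)].
\]
The first term is controlled by Gaussian domination. The second is the expectation of $\sum\nu_C(f)$ over the clusters meeting $S_n$. By Lemma~\ref{lm-abs}, it increases if $K_n$ is replaced by $S_n\cup T_n$.

Let $\P^*$ be $\P_{T_n}$ conditioned on $m$ taking a constant value $k$ on $S_n$. This is a centered Gaussian measure on a sublattice. The variance of $k$ is at most $\beta^{-1}$ times the effective resistance between $S_n$ and $T_n$. That resistance is bounded, since $cn$ disjoint straight paths join $S_n$ to $\partial Q$. As $0$ is the most likely value of $k$, we get $\P^*(k=0)\ge c$. By Lemma~\ref{lm-island}, also $\P^*(k=1)\ge c$. The second term is therefore at most
\[
\E^*[m(f)\mid k=1]\le C\,\E^*[m(f)^2]^{1/2}\le C\,G^n_{T_n}(f)^{1/2},
\]
and \eqref{eq-green} applies.
\end{proof}

\section{Proof of Theorem~\ref{thm-sle}}\label{sec-sle}
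\subsection{Overview of the proof}
Let $\beta=\beta_c$. We need to turn curves in $\A$ into lattice paths on which $m\ge1$. The following proposition does this in the interior, and the lemma after it attaches such paths to the boundary.

\begin{proposition}\label{prop-local}
Let $W\subset D$ be compact, $R>0$ and $r_n\to0$. With $\P^{01}_n$-probability tending to one, any two vertices of $\cC_n\cap W$ within distance $r_n$ of each other are joined by an open path of diameter at most $2R$.
\end{proposition}

\begin{lemma}\label{lm-stub}
Let $p\in\partial^1$, $R>0$ and $r_n\to0$. With $\P_n^{01}$-probability tending to one, some path in $\{m\ge1\}\cap B(p,R)$ joins $\partial^1_n$ to a vertex of $D_n$ at distance at least $r_n$ from $\partial D_n$.
\end{lemma}

We first deduce Theorem~\ref{thm-sle}. In both statements the sequence $r_n\to0$ is arbitrary. Hence the supremum of the $r\le1$ for which the event holds is bounded away from zero in probability. Consider these suprema for a countable exhausting family of sets $W$, a countable dense set of points $p$, and rational $R$. Do the same for $1-m$, with its own open edges.

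Pass to a subsequence and use Skorokhod's representation. We may then assume that $m$, the two clusters, $\gamma_n$ and all the suprema converge almost surely, the suprema to positive limits. The limits of the clusters are given by Theorem~\ref{thm-fps}. The limit $\gamma$ of $\gamma_n$ is a connected subset of $\overline D$ containing $a$ and $b$. Since $\eta$ is a simple arc, it suffices to prove that $\gamma\subset\eta$.

Let $F\subset D^1$ be compact. By \eqref{eq-carpet}, a Jordan curve $\xi\subset\A\cap D^1$ surrounds $F$. Take $R$ much smaller than the distance from $\xi$ to $F\cup\partial D$. Choose finitely many closely spaced points along $\xi$, and approximate them by vertices of $\cC_n$. By Proposition~\ref{prop-local}, consecutive vertices are joined by open paths of diameter at most $2R$. These paths form a closed path in $\{m\ge1\}$ which winds around every point near $F$, and not around $a_n$. The set $\gamma_n$ cannot meet such a path. Hence $\gamma\cap D^1=\emptyset$.

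Now let $x\in\partial^1$. Choose $p,q\in\partial^1$ on opposite sides of $x$. Take $R$ so small that the closed balls of radius $R$ about $p$ and $q$ avoid each other and $\overline{D^0}\cup\{x\}$, and meet $\partial D$ only on their own sides of $x$. The two paths of Lemma~\ref{lm-stub} end in a fixed compact, path-connected set $F\subset D^1$, which $\gamma_n$ avoids for large $n$. Joining their ends within $F$, we obtain a crosscut of $D_n$ that is disjoint from $\gamma_n$ and stays a fixed distance from $x$. It separates $a_n$ from a fixed neighborhood of $x$ in $\overline{D_n}$. Hence $x\notin\gamma$.

The same arguments for $1-m$ show that $\gamma$ avoids $D^0\cup\partial^0$. Thus $\gamma=\eta$. \qed

\begin{proof}[Proof of Lemma~\ref{lm-stub}]
The event is increasing. We may therefore lower the boundary values to $0$ outside a short arc $I\subset\partial^1$ about $p$. By Theorem~\ref{thm-fps} and \eqref{eq-between}, the cluster of $I$ reaches distance $r_n$ from the boundary with probability tending to one. It remains to show that this cluster is unlikely to leave $B(p,R)$ when $I$ is short. Theorem~\ref{thm-fps} in $D$ would still allow it to run along $\partial D$, so we enlarge the domain.

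Fix a closed arc $J\subset\partial D\cap B(p,R/2)$ with $p$ in its interior. Join its endpoints by an arc outside $\overline D$, so as to obtain a Jordan domain $D'\supset D$ with $\partial D'\cap\overline D=J$. A lattice approximation of the new arc, ending on $\partial D_n$, gives approximating domains $D'_n\supset D_n$. By Lemma~\ref{lm-abs}, the cluster of $I$ in $D_n$ is stochastically dominated by the cluster of $I$ in $D'_n$.

By Theorem~\ref{thm-fps} and \eqref{eq-between}, the latter lies in the limit within the union of $\partial D'$ and the region between $I$ and an $\SLE_4$ joining the endpoints of $I$. By conformal invariance, this region is contained in $B(p,R/2)$ with probability tending to one as $I$ shrinks to $p$. On that event the limit avoids $\overline D\setminus B(p,R)$, as required.
\end{proof}

\subsection{Large clusters}
Call a cluster of diameter at least $\delta$ a \emph{$\delta$-cluster}. In this section we show that two distinct $\delta$-clusters do not come close to each other. The first ingredient is proved in the appendix.

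\begin{lemma}\label{lm-small}
For every $\delta>0$ there is $c>0$ such that any centered field in $Q$ has no $\delta$-cluster with probability at least $c$.
\end{lemma}

Reveal the clusters one at a time. After each $\delta$-cluster, the conditional probability that there are no more is at least $c$. Hence the expected number of $\delta$-clusters is at most $1/c$.

\begin{lemma}\label{lm-mass}
Let $W\subset D$ be compact, $\delta>0$ and $\epsilon_n\to0$. The $\P_n^0$-probability that $W$ contains a $\delta$-cluster of mass at most $\epsilon_n$ tends to zero.
\end{lemma}
\begin{proof}
Suppose not. For small $s$, every $\delta$-cluster in $W$ crosses one of finitely many $3s\times s$ rectangles in the short direction. Along a subsequence, a fixed rectangle is therefore crossed by a cluster of mass at most $\epsilon_n$ with probability at least $c$. Use coordinates in which this rectangle is $[0,3]\times[0,1]$, rounding to the lattice throughout. We take $s$ small enough that $\Pi=[0,4]\times[0,1]$ lies in $D$.

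Given any such cluster, Lemma~\ref{lm-small} shows that with probability at least $c$ no other cluster crosses the rectangle. Sum over the possible clusters. We find that, with probability at least $c$, the leftmost open vertical crossing exists and belongs to a cluster of mass at most $\epsilon_n$. We show that this is impossible.

Condition on the leftmost crossing $\xi_n$, on the edges of the rectangle to its left, and on $|m|$ at the vertices of $\xi_n$ and of these edges. Let $\Lambda_n$ be the set of vertices in the interior of $\Pi$ to the right of $\xi_n$. Pin to zero the vertices of $\partial\Pi$ to the right of $\xi_n$. By Lemma~\ref{lm-abs}, this stochastically decreases the mass of the cluster of $\xi_n$. The heights on $\xi_n$ have one sign, say positive, and lowering them to $1$ decreases the mass again.

It thus suffices to consider the IV-GFF on $\Lambda_n$ with boundary values $1$ on $\xi_n$ and $0$ elsewhere, for an arbitrary deterministic sequence $\xi_n$. Let $\nu_n$ be the restriction of $m$ to the cluster of $\xi_n$. We must show that $\P(\nu_n(1)\le\epsilon_n)\to0$.

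Let $S_n$ consist of the top, right and bottom sides of $\Pi$. Let $T_n$ consist of $\LL_n\setminus Q$ and those components of $\xi_n\cap\{\frac18\le x_2\le\frac78\}$ that meet $\{\frac14\le x_2\le\frac34\}$. Along a subsequence, $\xi_n\to\xi$ and $T_n\to T$ is regular. Let $O$ be the component of the interior of $\Pi\setminus\xi$ adjacent to the right side.

Apply Lemma~\ref{lm-sweep} in $O$ with some $\varphi\ne0$. Take $\chi\ge0$ supported in $[-1,\frac72]\times[\frac13,\frac23]$ and positive on $[0,3]\times\{\frac12\}$. Then $f=\chi f_\epsilon$ satisfies $\int f\to\int\varphi H_O\chi>0$ and $G_T(f)\to0$ as $\epsilon\to0$. Apply Lemma~\ref{lm-boundary} to $1-m$, and \eqref{eq-dom} to the centered field $m-\nu_n$. This gives
\[
\limsup_n\E\Big|\nu_n(f)-\int f\Big|\le C\,G_T(f)^{1/2}.
\]
Since $\nu_n(f)\le\|f\|_\infty\nu_n(1)$, we get $\limsup_n\P(\nu_n(1)\le\epsilon_n)\le C\,G_T(f)^{1/2}/\int f$. Now let $\epsilon\to0$.
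\end{proof}

\begin{lemma}\label{lm-touch}
Let $\delta,\epsilon>0$ and $r_n\to0$. Uniformly over centered fields off $\delta$-regular sets $K_n$, the probability that a $\delta$-cluster of mass at least $\epsilon$ comes within distance $r_n$ of $K_n$ tends to zero.
\end{lemma}
\begin{proof}
Suppose that the probability is at least $c$ along a sequence, with $K_n\to K$. By the independence of the signs, $\E\sum_C\nu_C(f)^2=\E[m(f)^2]$. Apply this identity and \eqref{eq-dom} to a cutoff $f$ supported in a thin neighborhood of $K$. We see that, with probability at least $c$, the cluster also contains a point at a fixed positive distance from $K$. By symmetry we may also require it to be positive.

Let $\widetilde\P$ have density proportional to $e^{m(1)}$ with respect to the centered law. Under $\widetilde\P$, mark each vertex $j$ independently with probability $1-\exp(-2n^{-2}\max(m_j,0))$. Call a cluster marked if it contains a marked vertex. Let $A_n$ be the union of $K_n$ and the marked $\delta$-clusters, and let $A$ be a subsequential limit in law. By \eqref{eq-dom} and the Cauchy--Schwarz inequality, the event above still has probability at least $c$ under $\widetilde\P$. The cluster in question is marked with probability at least $1-e^{-2\epsilon}$. Thus the event
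\[
\cE=\{A\text{ contains a continuum meeting both }K\text{ and }K^c\}
\]
has positive probability. We now show that it has probability zero.

An unmarked vertex carries the extra weight $\exp(-n^{-2}|m_j|)$. Hence \eqref{eq-dom} applies to the field off the marked clusters, conditionally on them. Marked clusters are positive, so for continuous $f\ge0$,
\[
\frac{\E[e^{m(1-f)}]}{\E[e^{m(1)}]}=\widetilde\E[e^{-m(f)}]\le\widetilde\E\big[\E_{A_n}[e^{-m(f)}]\big].
\]
Let $g\in H^1_0(K^c)$ solve $-\Delta g=f$. Applying Proposition~\ref{prop-centered} to both sides, with $tf$ in place of $f$, we get
\begin{equation}\label{eq-capacity}
\widetilde\E\exp\Big(-\frac{t^2\sigma^2}2\big(G_K(f)-G_A(f)\big)\Big)\ge\exp\Big(-t\sigma^2\int g\Big),\qquad t>0 .
\end{equation}
By approximation in $L^2$, this holds for all bounded $f\ge0$.

Let $w\in H_0^1(K^c)$ solve $-\Delta w=1$. It is continuous on $\R^2$, since the components of $K$ are nondegenerate. Let $\theta$ be smooth, concave and nondecreasing, linear near $0$, with $\theta(0)=0$ and $\theta=1$ on $[1,\infty)$. Put $g_s=\theta(w/s)$. Then $f_s=-\Delta g_s$ is bounded and nonnegative in $K^c$, and $\int g_s\le|Q|$. Moreover,
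\[
G_K(f_s)-G_A(f_s)=\inf\{\cD(g_s-\psi):\psi\in C_c^\infty(A^c)\}.
\]
Each function $g_s-\psi$ is continuous, vanishes on $K$, and equals $1$ on $A\cap\{w\ge s\}$.

On $\cE$, some component of $A\setminus K$ accumulates at a point $q\in K$. Every sufficiently small circle about $q$ then meets both $K$ and $A\setminus K$. If the circle of radius $r$ meets $A\cap\{w\ge s\}$, the integral of $|\nabla(g_s-\psi)|^2$ over it is at least $1/(2\pi r)$. Integrating in $r$ shows that $G_K(f_s)-G_A(f_s)\to\infty$ on $\cE$ as $s\to0$. By \eqref{eq-capacity}, $\widetilde\P(\cE^c)\ge e^{-t\sigma^2|Q|}$. Letting $t\to0$ gives $\widetilde\P(\cE)=0$.
\end{proof}

\begin{corollary}\label{cor-pair}
Let $W\subset D$ be compact, $\delta>0$ and $r_n\to0$. The $\P_n^0$-probability that $W$ contains two distinct $\delta$-clusters within distance $r_n$ of each other tends to zero.
\end{corollary}
\begin{proof}
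By Lemma~\ref{lm-mass}, we may assume that both have mass at least a fixed $\epsilon>0$. Given that $C$ is a $\delta$-cluster, the remaining field is centered off the $\delta$-regular set $C\cup(\LL_n\setminus D_n)$. Summing over $C$, we bound the probability by the expected number of $\delta$-clusters times the uniform bound of Lemma~\ref{lm-touch}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-local}}
Two arms of $\cC_n$ that are not connected locally still belong to the same cluster. To apply Corollary~\ref{cor-pair}, we cut them off from the rest of it. Let $\Cr=\Cr(z,\rho,R)$ be the event that an open path joins $B(z,3\rho)$ to the complement of $B(z,R)$. For smooth $g_1,g_2$, put
\[
H_M=\{X_{g_1}\le-3M,\ X_{g_2}\ge3M\}.
\]
Let $p_M$ be the probability of the same inequalities for a centered Gaussian pair with covariance $\sigma^2\int\nabla g_i\cdot\nabla g_k$. The next lemma is also proved in the appendix.

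\begin{lemma}\label{lm-annulus}
Let $\overline{B(z,R)}\subset D$. There are $\rho>0$ and smooth $g_1,g_2$ supported in $\{3\rho<|x-z|<R\}$ such that $p_M>0$ and
\[
\limsup_n\P_n^0(H_M\cap\Cr)=o(p_M)\qquad\text{as }M\to\infty .
\]
\end{lemma}

We may assume that $R$ is small. Cover $W$ by finitely many balls $B(z,\rho)$, with $\rho$ given by the lemma. For one such ball, let $\cE$ be the following event. There are two vertices of $B(z,2\rho)$ within distance $r_n$ of each other, each joined to the inner vertex boundary of $B(z,3\rho)$ by a positive open path, which are not joined to each other by an open path in $B(z,R)$. By Lemma~\ref{lm-contiguity}, it suffices to prove that $\P^0_n(\cE)\to0$.

Let $\cF$ be generated by the heights and edges in $B(z,3\rho)$. Let $\cN$ be the event that no positive open path joins this ball to the complement of $B(z,R)$. Given $\cF$, both $\cE$ and $\cN$ are decreasing in the positive open edges. On $\cE\cap\cN$, the ball $B(z,R)$ contains two distinct $\rho/2$-clusters within distance $r_n$. The FKG inequality and Corollary~\ref{cor-pair} give
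\begin{equation}\label{eq-cut}
\E_n^0\big[\P^0_n(\cE\mid\cF)\,\P_n^0(\cN\mid\cF)\big]\le\P_n^0(\cE\cap\cN)\to0 .
\end{equation}
On the other hand,
\[
\P_n^0(\cN\mid\cF)\ge\P_n^0(H_M\mid\cF)-\P_n^0(H_M\cap\Cr\mid\cF).
\]
The first term tends to $p_M$ in probability, by Corollary~\ref{cor-conditional} applied to linear combinations of $g_1$ and $g_2$. By Lemma~\ref{lm-annulus} and Markov's inequality, it follows that
\[
\lim_{M\to\infty}\limsup_n\P^0_n\big(\P_n^0(\cN\mid\cF)<p_M/2\big)=0 .
\]
Together with \eqref{eq-cut}, this gives $\P^0_n(\cE)\to0$. \qed

\appendix
\section{Appendix: Proofs of Lemmas~\ref{lm-small} and \ref{lm-annulus} and Proposition~\ref{prop-square}}
The arguments here use only Section~\ref{sec-prelim}. On $\T_n$, let $\M$ be the infinite measure obtained from $\P_\emptyset$ by giving the additive constant the counting measure on $\Z$. Edges are opened according to \eqref{eq-open}. A \emph{bump} is a nonnegative smooth function $f$, normalized so that $n^{-2}\sum_jf(j)=1$. For a bump $f$ and an interval $I$,
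\begin{equation}\label{eq-flat}
\M(m(f)\in I)\le|I|+1 .
\end{equation}
The restriction of $\M$ to $\{0\le m(f)<1\}$ is a probability measure with the same gradient law as $\P_\emptyset$.

\subsection{Crossing an annulus}
Let $f_3$ be a radial bump about $z$, supported in $\{R/4<|x-z|<R/2\}$. We prove Lemma~\ref{lm-annulus} for three measures $\P$:
\begin{enumerate}[(i)]
\item $\P^0_n$;
\item $\P_B$ on $\T_n$, where $B$ is a fixed ball disjoint from $B(z,R)$;
\item the restriction of $\M$ to $\{0\le m(f_3)<1\}$.
\end{enumerate}

For a large constant $N$, let $f_2$ and $f_1$ be the bumps obtained by shrinking $f_3$ about $z$ by factors $N$ and $N^2$. Order the vertices. On $\Cr$, let $C$ be the crossing cluster with the earliest vertex. For $i=1,2$, write $m(f_i)=\pm\nu_C(f_i)+Y_i$, according to the sign of $C$.

Given $C$ and its heights, the remaining field is a centered field conditioned to have no earlier crossing cluster. This event is decreasing in $\omega$. The conditional expectation of $e^{tY_i}$ given $(|m|,\omega)$ is $\prod_{C'\ne C}\cosh(t\nu_{C'}(f_i))$, which is increasing in $(|m|,\omega)$. By Lemma~\ref{lm-abs} and \eqref{eq-dom},
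\[
\E[e^{tY_i}\mid C,\ m|_C]\le\exp\big(t^2G_C^n(f_i)/2\beta\big)\le e^{C_0t^2}.
\]
The last bound is the Poincar\'e inequality for functions vanishing on a path that crosses an annulus. It is scale invariant, so $C_0$ does not depend on $N$. In cases (i) and (ii) we conclude that
\begin{equation}\label{eq-sign}
\P(\Cr,\ C\text{ positive},\ m(f_1)\le-M)+\P(\Cr,\ C\text{ negative},\ m(f_2)\ge M)\le C_1e^{-cM^2}.
\end{equation}
In case (iii) we argue under $\M$. Conditionally on $C$, the variable $Y_1$ lies in a fixed interval with probability at least $1/2$. By \eqref{eq-flat}, the $\M$-measure of $\{\Cr,\ C\text{ positive},\ k\le\nu_C(f_1)<k+1\}$ is therefore bounded uniformly in $k\ge0$. Summing the bounds $e^{-c(M+k)^2}$ over $k$ controls the first term of \eqref{eq-sign}. The second term is treated in the same way.

Let $g_i^0$ be the compactly supported radial solution of $-\Delta g^0_i=f_i-f_3$. It is constant near $z$. Points have zero capacity, so we can alter $g^0_i$ near $z$ by a smooth function of Dirichlet energy at most $1$ to obtain a function $g_i$ that vanishes near $z$. Choose $\rho$ so that $g_1$, $g_2$ and $f_1$ vanish on $B(z,4\rho)$.

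The variables $m(f_3)$ and $m(f_i)-m(f_3)-X_{g_i}$ have Gaussian tails, with constants that do not depend on $N$ when $n$ is large. If they are at most $M$ in absolute value, then $H_M$ implies $m(f_1)\le-M$ and $m(f_2)\ge M$. Hence \eqref{eq-sign} gives
\[
\limsup_n\P(H_M\cap\Cr)\le C_2e^{-cM^2},
\]
with $c$ independent of $N$. On the other hand, $g_2^0$ and $g_1^0-g^0_2$ have Dirichlet energies $\frac1{2\pi}\log N+O(1)$ and bounded inner product. So $p_M\ge c_N\exp(-C_3M^2/\log N)$, with $C_3$ independent of $N$. Taking $N$ large proves Lemma~\ref{lm-annulus} in all three cases. \qed

\medskip
In particular, if $g_1$ and $g_2$ are saturated, then $\P(H_M)\to p_M$, and therefore
\begin{equation}\label{eq-nocross}
\P(\Cr^c)\ge c .
\end{equation}

\subsection{Reflection}
From now on $n$ is a multiple of $8$. Let $\tau$ be the reflection of $\T_n$ in two opposite lattice lines. Let $H$ be one of the two open halves of the torus between these lines. Suppose that $K_n$, possibly empty, is invariant under $\tau$, and that $g\in C_c^\infty(H)$ is saturated for $(K_n)$. Put $v=\sigma^2\cD(g)$, and let $V$ be the conditional expectation of $X_g^2$ given the heights outside $H$.

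The function $g\circ\tau$ is also saturated. So $X_g$ and $X_{g\circ\tau}$ converge with all moments to independent Gaussians of variance $v$. By the Markov property and symmetry, $\E_{K_n}[V^2]=\E_{K_n}[X_g^2X_{g\circ\tau}^2]\to v^2$. Since also $\E_{K_n}[V]\to v$,
\begin{equation}\label{eq-reflect}
\E_{K_n}[(V-v)^2]\to0 .
\end{equation}

Now let $K_n'$ be a set outside $H$. Let $\cE$ be the event that all clusters meeting $K'_n$ stay in a given closed set disjoint from $\overline H$. Revealing these clusters and using \eqref{eq-dom}, we get
\begin{equation}\label{eq-pin}
\E_{K_n}[V;\cE]=\E_{K_n}[X_g^2;\cE]\le\P_{K_n}(\cE)\,\Var_{K_n\cup K_n'}(X_g).
\end{equation}
If $K_n\neq\emptyset$ and $\P_{K_n}(\cE)\ge c$, it follows that $g$ is saturated for $(K_n\cup K'_n)$. If $K_n=\emptyset$, then \eqref{eq-pin} holds with $\M$ in place of $\P_{K_n}$.

\subsection{Pinning a ball}
Take $z=0$ and $R=1/16$ in case (iii). Put $B=B(0,3\rho)$ and $\cE=\Cr^c$. By Theorem~\ref{thm-torus} and \eqref{eq-nocross}, $\M(\cE)\ge c$.

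Let $f$ be a bump supported in $\{1/16<|x|<1/8\}$. On $\cE$, the conditional second moment of $m(f)$ given the clusters meeting $B$ is bounded. Hence
\[
\M(\cE,\ |m(f)|\le L)\ge(1-CL^{-2})\,\M(\cE),
\]
and $\M(\cE)<\infty$ by \eqref{eq-flat}. Let $H=\{1/8<x_1<5/8\}$ and $g\in C_c^\infty(H)$. By \eqref{eq-pin},
\[
\M(\cE)\Var_B(X_g)\ge v\,(1-CL^{-2})\,\M(\cE)-(2L+1)\,\E_\emptyset|V-v| .
\]
Let $n\to\infty$ and then $L\to\infty$. By \eqref{eq-reflect}, $g$ is saturated for $B$. By the symmetries of the square and a partition of unity, so is every smooth function supported outside $[-1/8,1/8]^2$.

We can now use \eqref{eq-nocross} in case (ii), at any $z\notin[-1/8,1/8]^2$ and for any small $R$. Let $W$ be a compact set disjoint from this square, and cover it by finitely many of the resulting balls $B(z,3\rho)$. The events $\Cr^c$ are decreasing in $\omega$. Lemma~\ref{lm-abs} therefore gives, for every $\delta>0$,
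\begin{equation}\label{eq-smalltorus}
\P_B(\text{no $\delta$-cluster meets }W)\ge c .
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lm-small}]
Shrink $Q$ by a large fixed multiple of $8$, and place it in the torus away from $[-1/8,1/8]^2$. A centered field in $Q$ then has a density with respect to $\P_B$ that is decreasing in $|m|$. The claim follows from Lemma~\ref{lm-abs} and \eqref{eq-smalltorus}.
\end{proof}

\subsection{Pinning two lines}
\begin{proof}[Proof of Proposition~\ref{prop-square}]
Let $g\in C_c^\infty((1/8,3/8)^2)$ and $\ell_i=\{x_i=-1/4\}$. We know that $g$ is saturated for $B$. Apply \eqref{eq-pin} with $H=\{0<x_1<1/2\}$, $K_n=B$ and $K'_n=\ell_1$. By \eqref{eq-smalltorus}, the clusters meeting $\ell_1$ stay within distance $1/8$ of it with probability at least $c$. So $g$ is saturated for $B\cup\ell_1$.

The set $B\cup\ell_1$ is invariant under $x_2\mapsto-x_2$. By Lemma~\ref{lm-abs}, \eqref{eq-smalltorus} also holds for $\P_{B\cup\ell_1}$. We may therefore repeat the step with $H=\{0<x_2<1/2\}$ and $K_n'=\ell_2$. It follows that $g$ is saturated for $B\cup\ell_1\cup\ell_2$, and hence for $\ell_1\cup\ell_2$.

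The complement of $\ell_1\cup\ell_2$ is the square $(-1/4,3/4)^2$, so the claim holds for this square. For a general $\Pi$ and general $n$, use a largest lattice square inside $\Pi$ whose side is a multiple of $8$ lattice spacings. After rescaling, the test function differs from a fixed one by a function of vanishing Dirichlet energy. Monotonicity in the domain and \eqref{eq-upper} complete the proof.
\end{proof}

\end{document}
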